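\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Level sets of the C$\beta$E field]{Multiplicative chaos from level sets of the C$\beta$E characteristic polynomial at all heights below the maximum}
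\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for every $\beta>0$, that the normalized level sets of the log characteristic polynomial of the circular $\beta$-ensemble converge to Gaussian multiplicative chaos, uniformly over all nonnegative heights whose distance to the maximum diverges. This range is optimal, and at its upper end the limit is the critical chaos. The theorem of Junnila, Lambert and Webb is the case $\beta=2$ at a fixed subcritical fraction of the maximum. It follows that the Fyodorov--Keating law for the volume of a level set holds on the whole range, after a correction of the normalization which is needed exactly at distance $O(\log\log N)$ from the maximum. The results also hold for the eigenvalue counting function. The proof rests on a reflection argument for complex martingales.
\end{abstract}

\maketitle

\section{Introduction}

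\subsection{Background and motivation}
Let $\T=\R/2\pi\Z$, let $dx$ be its uniform probability measure, and write $|E|$ for the measure of $E\subset\T$. The circular $\beta$-ensemble (C$\beta$E) is the law on $\T^N$ with density proportional to $\prod_{j<k}|e^{\ii\theta_j}-e^{\ii\theta_k}|^\beta$. For $\beta=2$ it describes the spectrum of a Haar unitary matrix (CUE). We consider the field
\begin{equation}\label{eq:XN}
X_N(x)=\sqrt\beta\,\Re\big(\sigma\log P_N(e^{\ii x})\big),\qquad \log P_N(z)=\sum_{j=1}^N\log(1-ze^{-\ii\theta_j}),\qquad \sigma\in\{1,\ii,-\ii\}.
\end{equation}
The choice $\sigma=1$ gives the modulus of the characteristic polynomial $P_N$, and $\sigma=\pm\ii$ gives the centered counting function. As $N\to\infty$, $X_N$ approaches the Gaussian field $X$ with covariance $-\log|e^{\ii x}-e^{\ii y}|$. For $0\le\gamma<\sqrt2$, let $\mu_\gamma$ be the Gaussian multiplicative chaos (GMC) of $X$, normalized by $\E\mu_\gamma=dx$. Its mass obeys the formula predicted in \cite{FB} and proved in \cite{Remy,CN}:
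\begin{equation}\label{eq:FB}
\Gamma(1-\gamma^2/2)\,\mu_\gamma(\T)\overset{\rm law}{=}\mathbf e^{-\gamma^2/2},\qquad \mathbf e\text{ a standard exponential variable.}
\end{equation}

Fyodorov and Keating \cite{FK} conjectured that the same law governs the volume of the level sets of the CUE field. In our notation, for $\beta=2$, $\sigma=1$ and fixed $\gamma\in(0,\sqrt2)$, the conjecture reads
\begin{equation}\label{eq:FK}
\Gamma(1-\gamma^2/2)\,\frac{|\{X_N\ge\gamma\log N\}|}{\P(X_N(0)\ge\gamma\log N)}\longrightarrow\mathbf e^{-\gamma^2/2}\quad\text{in law.}
\end{equation}
By extrapolating this formula to $\gamma=\gamma_N\to\sqrt2$, where the Gamma factor has a pole, they recovered the predicted location of the maximum,
\begin{equation}\label{eq:mN}
m_N=\sqrt2\log N-\vartheta\log\log N,\qquad\vartheta=\tfrac{3}{2\sqrt2}.
\end{equation}
The heuristics for general $\beta$ are in \cite[Appendix B]{FGK}. Junnila, Lambert and Webb \cite[Theorem 1.2]{JLW} proved \eqref{eq:FK} by showing that the normalized measure on the level set converges to $\mu_\gamma$. Their proof needs $\beta=2$, since it uses Toeplitz determinants, and it needs $\gamma<\sqrt2$ to be fixed.

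Much is now known about other functionals of $X_N$ for every $\beta$. Lambert and Najnudel \cite{LN} proved that the normalized exponential $e^{\gamma X_N}$ converges to $\mu_\gamma$ in the subcritical phase, and Fisher--Hartwig asymptotics were obtained in \cite{CMNN}. The sequence $\max X_N-m_N$ is tight \cite{CMN} and converges in law \cite{PZ}, and its limit was identified through the critical chaos in \cite{LNPZ}. These results do not give the asymptotic size of a level set at a diverging distance from the maximum.

Near-critical level sets have been studied in Gaussian models with an exact Markov structure. For branching Brownian motion, the levels close to the maximum are treated in \cite{CHL}, and Flath \cite{Flath} proved a law of large numbers at sublinear distances from it. For the discrete free field, see \cite{BL} for subcritical levels and \cite{BGL} for near-maxima. The purpose of this article is to treat all $\beta$ and all these heights in a single statement for the characteristic polynomial.

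\subsection{Main results}
We realize all the $P_N$, and the field $X$, on one probability space by the coupling of Killip and Nenciu \cite{KN}, which is recalled in Section~\ref{sec:cbe}. For a continuous function $g:\T\to\R$ and $0\le u<m_N$, define
\begin{equation}\label{eq:nu}
\nu_{N,u}(dx)=\frac{\log N}{m_N-u}\cdot\frac{\1\{X_N(x)\ge u+g(x)\}}{\P(X_N(0)\ge u)}\,dx,\qquad\qquad
\bar\mu_\gamma=\frac{\mu_\gamma}{\sqrt2-\gamma}.
\end{equation}
Our proof provides a version of $\gamma\mapsto\bar\mu_\gamma$ which extends weakly continuously to $[0,\sqrt2]$, and we always use this version. The endpoint $\bar\mu_{\sqrt2}$ is the critical GMC, up to the choice of a normalizing constant \cite{APS,Powell}.

\begin{theorem}\label{thm:cbe}
Let $\beta>0$, $\sigma\in\{1,\ii,-\ii\}$ and $f,g\in C(\T,\R)$. For every sequence $r_N\to\infty$,
\begin{equation}\label{eq:main}
\sup_{0\le u\le m_N-r_N}\Big|\nu_{N,u}(f)-\bar\mu_{u/\log N}\big(e^{-ug/\log N}f\big)\Big|\longrightarrow0\quad\text{in probability.}
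\end{equation}
In particular, if $u_N\ge0$, $u_N/\log N\to\gamma\in[0,\sqrt2]$ and $m_N-u_N\to\infty$, then $\nu_{N,u_N}\to e^{-\gamma g}\bar\mu_\gamma$ weakly in probability.
\end{theorem}

For $\beta=2$, $\sigma=1$ and $u_N=\gamma\log N$ with $0<\gamma<\sqrt2$, this gives \cite[Theorem 1.2]{JLW}. The condition $r_N\to\infty$ cannot be weakened. Indeed, by \cite{PZ}, $\max X_N-m_N$ converges in law to the sum of a Gumbel variable and an independent variable. So if $m_N-u_N$ is bounded above, the level set is empty with probability bounded away from zero, and no normalization can produce a limit with almost surely positive mass. The extremal landscape which appears in that regime is described in \cite{PZ}.

\begin{corollary}\label{cor:FK}
Let $\beta>0$, $u_N\ge0$, $u_N/\log N\to\gamma\in[0,\sqrt2]$ and $m_N-u_N\to\infty$. Then
\[
\Gamma\Big(1-\frac{u_N^2}{m_N^2}\Big)\frac{|\{X_N\ge u_N\}|}{\P(X_N(0)\ge u_N)}\longrightarrow\mathbf e^{-\gamma^2/2}\quad\text{in law.}
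\]
The same convergence with the factor $\Gamma\big(1-u_N^2/(2\log^2N)\big)$ of \eqref{eq:FK} holds if and only if $(m_N-u_N)/\log\log N\to\infty$.
\end{corollary}

\subsection{Notation and general assumptions}
We isolate the properties of the field that the proof uses. Let $(\F_t)_{t\ge0}$ be a filtration, and let $S_t,T_t$ be $\F_t$-measurable continuous real functions on $\T$ with $S_0=T_0=0$. They should be thought of as the real and imaginary parts of a complex field seen at scale $e^{-t}$. For $z\in\C$ and $\kappa\in\R$, put
\[
\mathcal E^{z,\kappa}_{s,t}(x)=\exp\Big(z(S_t-S_s)(x)+\ii\kappa(T_t-T_s)(x)-\tfrac12(z^2-\kappa^2)(t-s)\Big).
\]
We write $|x-y|$ for the distance on $\T$. We suppose that the following holds for some $a,c>0$. The error bounds are deterministic. They are uniform for $x,y\in\T$, for $0\le s\le t\le s+2$, and for $(z,\kappa)$ in compact subsets of $\{\Re z\ge-a\}\times\R$.

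\begin{assumption}\label{ass:one}
For each $x$, the increment $(S_t-S_s,T_t-T_s)(x)$ is independent of $\F_s$, its law does not depend on $x$, and $\E\,\mathcal E^{z,\kappa}_{s,t}(x)=1+O(e^{-cs})$.
\end{assumption}

\begin{assumption}\label{ass:two}
We have $\E\big[\mathcal E^{z,\kappa}_{s,t}(x)\overline{\mathcal E^{z,\kappa}_{s,t}(y)}\,\big|\,\F_s\big]=1+O\big((1+e^s|x-y|)^{-c}\big)$.
\end{assumption}

\begin{assumption}\label{ass:peak}
For all integers $j\ge0$, almost surely, $|\{S_j\ge\max S_j-1\}|\ge ce^{-j}$.
\end{assumption}

Multiplying the estimates of Assumption~\ref{ass:one} over unit time intervals gives
\begin{equation}\label{eq:Psi}
\Psi_t(z):=\E e^{zS_t(x)-z^2t/2}\longrightarrow\Psi(z)\qquad(t\to\infty),
\end{equation}
locally uniformly in $\Re z\ge-a$. The function $\Psi$ is continuous, and positive for real $z$.

From now on $n=\log N$. Let $\omega$ be uniform on $\T$ and $\F_0$-measurable, and let $\kappa_1,\kappa_2\in\R$. Let $h:\T\to[-\infty,\infty)$ be bounded above, and finite and continuous on $\T\setminus\{0\}$. We consider
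\begin{equation}\label{eq:general}
X_N(x)=S_n(x)+h(\psi_N(x)),\qquad\psi_N(x)=\omega+Nx+\kappa_1S_n(x)+\kappa_2T_n(x).
\end{equation}
The term $h(\psi_N)$ models the oscillation of the field between consecutive eigenvalues.

\subsection{General results}
In this setting, $\mu_\gamma$ denotes the almost sure weak limit of the measure-valued martingale $e^{\gamma S_j(x)}dx/\E e^{\gamma S_j(0)}$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:one}--\ref{ass:peak}, the family $\bar\mu_\gamma=\mu_\gamma/(\sqrt2-\gamma)$ has a version which extends weakly continuously to $[0,\sqrt2]$. Moreover, \eqref{eq:main} holds for the field \eqref{eq:general}, all $f,g\in C(\T,\R)$ and all $r_N\to\infty$.
\end{theorem}

This theorem does not contain the abstract theorem of \cite{JLW}, which needs no filtration and applies in any dimension. In exchange for the filtration, it reaches every height below the maximum, and it uses exponential moments only for bounded complex parameters.

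\subsection{Organization of the paper}
Section~\ref{sec:steps} divides the proof of Theorem~\ref{thm:main} into four steps, and Section~\ref{sec:proof} gives the details. Section~\ref{sec:cbe} checks the assumptions for the C$\beta$E and deduces Theorem~\ref{thm:cbe} and Corollary~\ref{cor:FK}. Appendix~\ref{sec:ballot} contains a ballot estimate.

\section{Main steps of the proof of Theorem~\ref{thm:main}}\label{sec:steps}

We recover the level sets from complex exponentials of $S_n$ by Fourier inversion, as Biggins \cite{Biggins} did for branching random walks at subcritical heights. Close to the maximum this does not work directly. The remedy is the method of images: from the statistic at height $m_N-r$ we subtract its mirror image at height $m_N+r$. The image is negligible, because the field does not reach that height. On the Fourier side, the subtraction leaves an odd function. This improves the error bound, and it produces the factor $m_N-u$ of \eqref{eq:nu} in the main term. As a result, only upper bounds on barrier probabilities are needed.

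\subsection{Notation}
Let $N$ be large and $J=\lfloor n\rfloor-1$. For integers $0\le j\le J$, put $j^+=j+1$ if $j<J$, and $J^+=n$. Define
\[
d_j=\vartheta\log\frac n{n-j},\qquad b_j=\sqrt2j-d_j,\qquad q_j=(1+j)^{-3/2}e^{\sqrt2d_j}.
\]
We also allow $N=\infty$, which means $J=\infty$ and $d_j=0$. Since $\sqrt2\vartheta=3/2$, for $i\le j$ we have
\begin{equation}\label{eq:dq}
0\le d_j-d_i\le\vartheta\log(1+j-i),\qquad q_i\le(1+j-i)^{3/2}q_j,\qquad q_j\le C\min(1+j,n-j)^{-3/2}.
\end{equation}
Fix $\eps_0=\min(1/4,\,a/2,\,\sqrt{c/8})$ and $\delta=\eps_0^2/8$. Constants $C$ never depend on $N$ or $j$. They may depend on the parameter $A$ below, while constants $C_*$ do not.

\subsection{Step 1, Truncation}
For $A\ge1$ we use a logarithmically bent barrier, in the manner of Bramson \cite{Bramson}:
\[
\B_j(x)=\{S_i(x)\le b_i+A\text{ for }i=0,\dots,j\},\qquad\B_j=\bigcap_{x\in\T}\B_j(x),\qquad\B=\bigcap_{j}\B_j.
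\]
Let $U_j(\lambda)=e^j\E[e^{\lambda(S_j(x)-b_j)};\B_j(x)]$, which does not depend on $x$. Let $\Theta(v)=e^{2\sqrt2v}$ for $v\ge0$ and $\Theta(v)=e^{\sqrt2v}(1-v)^{-4}$ for $v\le0$.

\begin{proposition}\label{prop:trunc}
\begin{enumerate}
\item For each $\lambda>\sqrt2$, $U_j(\lambda)\le C_*Ae^{(\lambda-\sqrt2)A}q_j$, with $C_*$ depending on $\lambda$.
\item $\P(\B^{\mathsf c})\le C_*Ae^{-\sqrt2A}$.
\item The sequences $\Xi_N=N\int\Theta(S_n-m_N)\,dx$ and $\sqrt j\int e^{\sqrt2S_j-j}dx$ are tight.
\end{enumerate}
\end{proposition}

By (2), it is enough to prove convergence in probability on the event $\B$, for each fixed $A$.

\subsection{Step 2, Increments of the complex martingales}
Let $f:\T\to\C$ be deterministic and measurable with $\|f\|_\infty\le1$, and let $\kappa\in\R$. We parametrize by $w=\sqrt2-z$ and set
\[
W_t(w)=\int f\,\mathcal E^{z,\kappa}_{0,t}\,dx,\qquad
I_j(w)=\1_{\B_j}\,e^j\int f\,e^{z(S_j-b_j)+\ii\kappa T_j}\big(\mathcal E^{z,\kappa}_{j,j^+}-1\big)dx.
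\]
These are entire functions of $w$. We write $W^\circ_t$ for $W_t$ when $f=1$ and $\kappa=0$. Since $-z^2/2+\sqrt2z-1=-w^2/2$,
\begin{equation}\label{eq:incr}
W_{j^+}(w)-W_j(w)=e^{-j(w^2-\kappa^2)/2-zd_j}I_j(w)\qquad\text{on }\B.
\end{equation}
The $I_j$ are nearly martingale differences, and we measure them in the norm
\[
\|Y\|_j^2=\E|Y|^2+e^{cj}\,\E\big|\E[Y\mid\F_j]\big|^2.
\]
Suppose that $Y_j$ is $\F_{j^+}$-measurable, with values in a Hilbert space. Apply Doob's inequality to the differences $Y_j-\E[Y_j|\F_j]$, and the Cauchy--Schwarz inequality to the sum of the $\E[Y_j|\F_j]$. This gives
\begin{equation}\label{eq:doob}
\E\sup_k\Big|\sum_{j\le k}Y_j\Big|^2\le C\sum_j\|Y_j\|_j^2.
\end{equation}

\begin{proposition}\label{prop:incr}
Uniformly in $f$, and for $\kappa$ and $\Im w$ in bounded sets,
\[
\|I_j(w)\|_j^2\le
\begin{cases}
Cq_j,&-2\le\Re w\le2\eps_0,\\
Ce^{((\Re w)^2-\delta)j},&\eps_0/2\le\Re w\le\sqrt2+\eps_0.
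\end{cases}
\]
\end{proposition}

\subsection{Step 3, The limiting measures}
For $\kappa=0$ and integers $\ell\ge1$, let
\[
V_\ell(w)=V_\ell(w;f)=\frac{W_\ell(w)-W_\ell(-w)}w,\qquad K_\ell=\{0\le\Re w\le\sqrt2,\ |\Im w|\le\ell^{-1/2}\}.
\]
At $w=0$ this is twice the derivative martingale. The next statement is thus a form of the relation between subcritical and critical limits due to Madaule \cite{Madaule} and to Aru, Powell and Sep\'ulveda \cite{APS}; see \cite{CP} for complex parameters in branching Brownian motion.

\begin{proposition}\label{prop:limit}
The continuous version of $(\bar\mu_\gamma)_{\gamma\in[0,\sqrt2]}$ in Theorem~\ref{thm:main} exists. For a trigonometric polynomial $f$, the following holds.
\begin{enumerate}
\item $\sup_{w\in K_\ell}|V_\ell(w;f)-\Psi(\sqrt2-\Re w)\bar\mu_{\sqrt2-\Re w}(f)|\to0$ almost surely as $\ell\to\infty$.
\item If $k\in\Z\setminus\{0\}$ and $\ell=\ell_N\to\infty$, then $\sup_{w\in K_\ell}|V_\ell(w;fe^{\ii kNx})|\to0$ in probability.
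\item $M:=\sup_\ell\sup_{-\sqrt2\le\eps\le\sqrt2}W^\circ_\ell(\eps)<\infty$ almost surely.
\end{enumerate}
\end{proposition}

\subsection{Step 4, Reflection and the local limit theorem}
We may assume $r_N\ge1$. For $u\in\mathcal L_N=[-\log n,m_N-r_N]$, put
\begin{equation}\label{eq:eps}
r=m_N-u,\qquad\eps_u=\frac rn\1\{r\ge\sqrt n\},\qquad\gamma_u=\sqrt2-\eps_u,\qquad\mathsf g(u)=\frac{e^{-u^2/2n}}{\sqrt{2\pi n}}.
\end{equation}
Then $\gamma_u\in(0,\sqrt2]$ because $\vartheta>1$, and $\gamma_u-u/n=O(n^{-1/2})$. Define a random measure on $\T\times\R\times\T$ by
\[
\rho_{N,u}(F)=\frac1{\mathsf g(u)}\int F\big(x,S_n(x)-u,\psi_N(x)\big)\,e^{\gamma_u(S_n(x)-u)}\,dx.
\]
Call a continuous function $\phi:\R\to\C$ \emph{admissible} if $\phi(y)=O((1+|y|)^{-4})$ and $\hat\phi(\xi)=\int\phi(y)e^{\ii\xi y}dy$ has compact support. Below, $dy$ is Lebesgue measure on $\R$ and $d\psi$ is the uniform probability measure on $\T$.

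\begin{proposition}\label{prop:llt}
Let $F(x,y,\psi)=f(x)\phi(y)e^{\ii k\psi}$, where $f$ is a trigonometric polynomial, $\phi$ is admissible and $k\in\Z$. Then
\begin{align}
\sup_{u\in\mathcal L_N}\Big|\frac nr\rho_{N,u}(F)-\Psi(\gamma_u)\int F\,\bar\mu_{\gamma_u}(dx)\,dy\,d\psi\Big|&\longrightarrow0\quad\text{in probability},\label{eq:llt}\\
\sup_{u\in\mathcal L_N}\Big|\E\rho_{N,u}(F)-\Psi(\gamma_u)\int F\,dx\,dy\,d\psi\Big|&\longrightarrow0.\label{eq:lltmean}
\end{align}
\end{proposition}

Theorem~\ref{thm:main} follows by passing from admissible functions to indicators, which we do in Section~\ref{sec:concl}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Proof of Proposition~\ref{prop:trunc}}
Lemma~\ref{lem:ballot} gives, for integers $k\ge0$,
\begin{equation}\label{eq:ballot}
e^j\,\P\big(\B_j(x),\ b_j+A-S_j(x)\in[k,k+1)\big)\le C_*A(1+k)e^{\sqrt2(k-A)}q_j.
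\end{equation}
Multiplying by $e^{\lambda(A-k)}$ and summing over $k$ proves (1).

On $\B_j\setminus\B_{j+1}$, Assumption~\ref{ass:peak} bounds $e^j\int e^{2(S_{j+1}-b_{j+1}-A)}dx$ below by a positive constant. We have $b_{j+1}\ge b_j$, and the last increment is independent of $\F_j$. Hence
\[
\P(\B_j\setminus\B_{j+1})\le C_*e^{-2A}U_j(2)\le C_*Ae^{-\sqrt2A}q_j.
\]
The sum of the $q_j$ is bounded by \eqref{eq:dq}, which proves (2).

For (3), note that $0\le(\log\Theta)'\le6$, so $\Theta(v+v')\le\Theta(v)(1+e^{6v'})$. Also $m_N-b_J$ and $q_J$ are bounded. We integrate out $S_n-S_J$ and use \eqref{eq:ballot} to obtain
\[
\E[\Xi_N;\B]\le Ce^J\,\E[\Theta(S_J(x)-b_J-A);\B_J(x)]\le C\sum_{k\ge0}(1+k)^{-3}.
\]
For the second sequence we take $N=\infty$, and Lemma~\ref{lem:ballot} gives $\E[e^{\sqrt2S_j(x)-j};\B]\le Cj^{-1/2}$. In both cases, tightness follows from (2). \qed

\subsection{Proof of Proposition~\ref{prop:incr}}
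Let $\eps=\Re w$, $\gamma=\sqrt2-\eps$ and
\[
Q_j(\gamma)=e^{2j}\iint\E\big[e^{\gamma(S_j(x)+S_j(y)-2b_j)};\B_j\big]\,(1+e^j|x-y|)^{-c}\,dx\,dy.
\]
Observe that $e^{-cj}\le C(1+e^j|x-y|)^{-c}$. Conditioning on $\F_j$ and using Assumptions~\ref{ass:one} and~\ref{ass:two}, we get $\E|I_j|^2\le CQ_j(\gamma)$ and $\E|\E[I_j|\F_j]|^2\le Ce^{-cj}Q_j(\gamma)$. Thus $\|I_j(w)\|_j^2\le CQ_j(\gamma)$. For $\gamma\ge\sqrt2$ the barrier gives $Q_j(\gamma)\le CQ_j(\sqrt2)$, so we may assume $\eps\ge0$.

Given $x,y$, let $i$ be the least integer in $[0,j]$ with $e^i|x-y|\ge1$, and let $i=j$ if there is none. Write $s=j-i$. The pairs with a given $i$ have measure at most $Ce^{-i}$, and they satisfy $(1+e^j|x-y|)^{-c}\le e^{-cs}$. Iterating Assumption~\ref{ass:two} gives
\[
\E\big[e^{\gamma(S_j-S_i)(x)+\gamma(S_j-S_i)(y)}\,\big|\,\F_i\big]\le e^{\gamma^2s}\prod_{k\ge0}(1+Ce^{-ck})\le Ce^{\gamma^2s}.
\]
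By \eqref{eq:dq}, $e^{-2\gamma(b_j-b_i)}\le(1+s)^3e^{-2\sqrt2\gamma s}$. We replace $\B_j$ by $\B_i$ and apply the Cauchy--Schwarz inequality at time $i$. As $2+\gamma^2-2\sqrt2\gamma=\eps^2$, the result is
\begin{equation}\label{eq:Q}
Q_j(\gamma)\le C\sum_{s=0}^j(1+s)^3e^{(\eps^2-c)s}\,U_{j-s}(2\gamma).
\end{equation}

If $\eps\le2\eps_0$, then $\eps^2\le c/2$ and $2\gamma\ge3/2$. So $U_{j-s}(2\gamma)\le CU_{j-s}(3/2)\le C(1+s)^{3/2}q_j$ by Proposition~\ref{prop:trunc} and \eqref{eq:dq}. This gives the first bound.

Now let $\eps_0/2\le\eps\le\sqrt2+\eps_0$. If $2\gamma\le\sqrt2$, we drop the barrier, and \eqref{eq:Psi} gives
\[
U_i(2\gamma)\le C(1+i)^{3/2}e^{(\eps^2-1+\gamma^2)i}\le C(1+i)^{3/2}e^{(\eps^2-1/2)i}.
\]
If $2\gamma\ge\sqrt2$, then $U_i(2\gamma)\le CU_i(\sqrt2)\le C(1+i)^{3/2}$. Since $2\delta\le\min(\eps^2,1/2,c)$, in both cases \eqref{eq:Q} is at most $C(1+j)^6e^{(\eps^2-2\delta)j}$. This gives the second bound. \qed

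\subsection{Proof of Proposition~\ref{prop:limit}}
We use the barrier with $N=\infty$, and $\kappa=0$. For $w=\eps+\ii\xi\in K_\ell$,
\begin{equation}\label{eq:super}
|W_\ell(-w)|\le\int e^{\sqrt2S_\ell-\ell}\,e^{\eps(S_\ell-\sqrt2\ell)-\ell(\eps^2-\xi^2)/2}dx\le Ce^{-\ell\eps^2/2}\,W^\circ_\ell(0)\qquad\text{on }\B.
\end{equation}
This also holds for the barrier with finite $N$, which is lower. Moreover $\sup_\ell W_\ell^\circ(0)<\infty$ almost surely, because $W^\circ_\ell(0)/\Psi_\ell(\sqrt2)$ is a positive martingale. We claim that
\begin{equation}\label{eq:cauchy}
\Delta_i(f):=\sup_{\ell\ge i}\sup_{w\in K_\ell}|V_\ell(w;f)-V_i(w;f)|\longrightarrow0\qquad(i\to\infty)
\end{equation}
in probability, uniformly over $\|f\|_\infty\le1$. We argue on $\B$.

First let $\eps\le\eps_0$. Let $H$ be the Hilbert space of square integrable analytic functions on $\{|w|<2\eps_0\}$. By \eqref{eq:doob} and Proposition~\ref{prop:incr},
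\[
Y_i:=\sup_{k}\Big\|\sum_{i\le j<k}I_j\Big\|_H\qquad\text{satisfies}\qquad\E Y_i^2\le Ci^{-1/2}.
\]
For large $i$ we have $|w|\le3\eps_0/2$, so $|G(w)-G(-w)|\le C|w|\,\|G\|_H$ for $G\in H$. By \eqref{eq:incr},
\[
V_\ell(w)-V_i(w)=\sum_{i\le j<\ell}e^{-jw^2/2}\,\frac{I_j(w)-I_j(-w)}w.
\]
For $w\in K_\ell$, the sequence $(e^{-jw^2/2})_{j\le\ell}$ is bounded. Its total variation is at most $C(\eps^2+\ell^{-1})\sum_{j\le\ell}e^{-j\eps^2/2}\le C$. Summation by parts gives $|V_\ell(w)-V_i(w)|\le CY_i$.

Next let $\eps\ge\eps_0$. The terms $W_\ell(-w)$ and $W_i(-w)$ are uniformly small by \eqref{eq:super}. On the rectangle $\eps_0/2\le\eps\le\sqrt2+\eps_0$, $\xi^2\le\delta/2$, Proposition~\ref{prop:incr} gives $\E|e^{-jw^2/2}I_j(w)|\le Ce^{-\delta j/4}$. By the mean value property, the same bound holds for the expected supremum over $K_i\cap\{\eps\ge\eps_0\}$ when $i$ is large. Summing over $j\ge i$ completes the proof of \eqref{eq:cauchy}.

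For fixed $i$, the Riemann--Lebesgue lemma and Montel's theorem show that $V_i(\cdot\,;fe^{\ii kNx})\to0$ locally uniformly. With \eqref{eq:cauchy}, this proves (2).

For fixed $f$, we have $\Delta_i(f)\to0$ almost surely along a subsequence. Hence, almost surely, $V_\ell(\cdot\,;f)$ converges uniformly on $[0,\sqrt2]$ to a continuous function $V(\cdot\,;f)$. Since each $V_i$ is continuous, also $\sup_{K_\ell}|V_\ell(w;f)-V(\Re w;f)|\to0$. By linearity this holds for all trigonometric polynomials at once.

For $\eps>0$, \eqref{eq:super} shows that $V(\eps;f)=\lim_\ell W_\ell(\eps)/\eps$. So $V(\eps;\cdot)$ is a positive functional with $|V(\eps;f)|\le\|f\|_\infty V(\eps;1)$, and by continuity the same is true at $\eps=0$. These functionals therefore extend to a weakly continuous family of finite measures. The family $V(\sqrt2-\gamma;\cdot)/\Psi(\gamma)$ is the required version of $\bar\mu_\gamma$, and (1) follows. Finally, (3) follows from (1), \eqref{eq:super} and $W^\circ_\ell(\eps)=\eps V_\ell(\eps;1)+W^\circ_\ell(-\eps)$. \qed

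\subsection{Proof of Proposition~\ref{prop:llt}}
We start with \eqref{eq:lltmean}. If $k\ne0$, averaging over $\omega$ gives $\E\rho_{N,u}(F)=0$. If $k=0$, let $b=\sqrt n(\gamma_u-u/n)$, which is bounded. Fourier inversion gives
\[
\E\rho_{N,u}(F)=\int f\,dx\cdot\frac1{\sqrt{2\pi}}\int\hat\phi\Big(\frac\xi{\sqrt n}\Big)\Psi_n\Big(\gamma_u-\frac{\ii\xi}{\sqrt n}\Big)e^{(b-\ii\xi)^2/2}\,d\xi.
\]
Since $\int e^{(b-\ii\xi)^2/2}d\xi=\sqrt{2\pi}$, \eqref{eq:lltmean} follows from \eqref{eq:Psi} and dominated convergence.

We turn to \eqref{eq:llt}. We work on $\B$, and $o(1)$ denotes a quantity whose supremum over the parameters tends to zero in probability. We may assume $\|f\|_\infty\le1$. With $y=S_n-u$,
\[
e^{\ii k\psi_N}=e^{\ii k(\omega+\kappa_1u)}\,e^{\ii k\kappa_1y}\,e^{\ii kNx}\,e^{\ii k\kappa_2T_n}.
\]
The first factor has modulus one, does not depend on $x$, and equals one for $k=0$, so we discard it. We absorb the second into $\phi$, which stays admissible. We define $W_t$ and $I_j$ using $f_N=fe^{\ii kNx}$ and $\kappa=k\kappa_2$.

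\subsubsection{The reflection}
Let $v=S_n(x)-m_N$ and $\eps=\eps_u$, and put
\[
D=N\int f_Ne^{\ii\kappa T_n}e^{(\sqrt2-\eps)v}\phi(r+v)\,dx,\qquad D^*=N\int f_Ne^{\ii\kappa T_n}e^{(\sqrt2+\eps)v}\phi(r-v)\,dx.
\]
Let $\Lambda(\eps)=e^{n\eps^2/2}n^{-\vartheta\eps}$, which is at least $1/2$ for large $N$. Let $\mathsf v(\eps)=\1_{k=0}\Psi(\sqrt2-\eps)\bar\mu_{\sqrt2-\eps}(f)$. The quantity to be estimated is $ne^{\gamma_ur}D/(rN\mathsf g(u))$. From $u=\sqrt2n-\vartheta\log n-r$ we compute
\[
\frac{ne^{\gamma_ur}}{N\mathsf g(u)}=\sqrt{2\pi}\,e^{-\eps r+(r+\vartheta\log n)^2/2n}=(1+o(1))\frac{\sqrt{2\pi}\,e^{(r-n\eps)^2/2n}}{\Lambda(\eps)}.
\]
As $|r-n\eps|\le\sqrt n$, it suffices to prove that
\begin{equation}\label{eq:goal}
\frac{D}{r\Lambda(\eps)}=\frac{e^{-(r-n\eps)^2/2n}}{\sqrt{2\pi}}\,\hat\phi(0)\,\mathsf v(\eps)+o(1).
\end{equation}
The integrand of $D^*$ is bounded by $C\Theta(v)$, so $|D^*|/(r\Lambda(\eps))\le C\Xi_N/r_N=o(1)$ by Proposition~\ref{prop:trunc}. We may therefore replace $D$ by $D-D^*$ in \eqref{eq:goal}.

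Set $\mathsf a_t(w)=t^{3/2-\vartheta w}e^{t(w^2-\kappa^2)/2}$ and $\ell=\lfloor n^{9/10}\rfloor$. By \eqref{eq:incr} and the choice of $d_j$,
\[
N\int f_Ne^{\ii\kappa T_n}e^{(\sqrt2-w)v}dx=\mathsf a_n(w)W_n(w)=\mathsf a_n(w)W_\ell(w)+\sum_{j=\ell}^J\mathsf a_{n-j}(w)I_j(w).
\]
Fourier inversion now gives
\begin{equation}\label{eq:reflect}
D-D^*=\frac1{2\pi}\int\hat\phi(\xi)e^{-\ii\xi r}\,(\mathcal M+\mathcal R)(\eps+\ii\xi)\,d\xi,
\end{equation}
where $\mathcal M$ and $\mathcal R$ are the odd entire functions
\begin{align*}
\mathcal M(w)&=\mathsf a_n(w)W_\ell(w)-\mathsf a_n(-w)W_\ell(-w),\\
\mathcal R(w)&=\sum_{j=\ell}^J\big(\mathsf a_{n-j}(w)I_j(w)-\mathsf a_{n-j}(-w)I_j(-w)\big).
\end{align*}
They do not depend on $u$. When $\eps=0$, we may replace $\hat\phi(\xi)e^{-\ii\xi r}$ in \eqref{eq:reflect} by its odd part. Since $\hat\phi$ is Lipschitz with compact support and $r\ge1$, this odd part is
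\begin{equation}\label{eq:odd}
-\ii\hat\phi(0)\sin(r\xi)+O(|\xi|),\qquad\text{and it is }O(\min(1,r|\xi|)).
\end{equation}

\subsubsection{Control of $\mathcal R$}
We claim that for $w=\eps+\ii\xi$, with any $\eps\in[0,\sqrt2+\eps_0]$ and $\xi$ in a bounded set,
\begin{equation}\label{eq:R}
\big(\E|\mathcal R(w)|^2\big)^{1/2}\le C|w|\,\Lambda(\eps)\,e^{-\delta\ell\eps^2/10}\,(n^{-1/2}+|\xi|)^{-11/4}.
\end{equation}
If $\eps\ge\eps_0$, Proposition~\ref{prop:incr} and the triangle inequality bound the left side by $n^Ce^{n\eps^2/2-\delta\ell/2}$. This suffices, since $\eps^2<3$.

Let $\eps\le\eps_0$ and write $t=n-j$. The $j$th term of $\mathcal R(w)$ equals
\[
t^{3/2}e^{t(w^2-\kappa^2)/2}\int_{-w}^w\frac{d}{d\zeta}\big(t^{-\vartheta\zeta}I_j(\zeta)\big)\,d\zeta.
\]
By Proposition~\ref{prop:incr} and Cauchy's formula, $\|I_j(\zeta)\|_j+\|I_j'(\zeta)\|_j\le C\sqrt{q_j}$ on the segment $[-w,w]$. Also
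\[
e^{t\eps^2/2}n^{\vartheta\eps}\le\Lambda(\eps)e^{-\ell\eps^2/2+2\vartheta\eps\log n}\le C\Lambda(\eps)e^{-\ell\eps^2/4}.
\]
Thus \eqref{eq:doob} gives
\[
\E|\mathcal R(w)|^2\le C|w|^2\Lambda(\eps)^2e^{-\ell\eps^2/2}\sum_{j=\ell}^Jt^3\log^2(2t)\,e^{-t\xi^2}q_j.
\]
By \eqref{eq:dq}, the terms with $j\le n/2$ sum to at most $Cn^3\ell^{-1/2}(\log n)^2e^{-n\xi^2/2}\le Cn^{11/4}e^{-n\xi^2/2}$. The other terms sum to at most $C\sum_jt^{7/4}e^{-t\xi^2}$. Both bounds are $O((n^{-1/2}+|\xi|)^{-11/2})$, which proves \eqref{eq:R}.

Let $\operatorname{supp}\hat\phi\subset[-L,L]$. Let $E(u)$ be the modulus of the contribution of $\mathcal R$ to \eqref{eq:reflect}, divided by $r\Lambda(\eps_u)$. For $r_N\le r<\sqrt n$, \eqref{eq:odd} gives
\[
E(u)\le C\int_{-L}^L\min(r_N^{-1},|\xi|)\,|\mathcal R(\ii\xi)|\,d\xi.
\]
The right side does not depend on $u$. By \eqref{eq:R}, its mean is at most $C\int\min(r_N^{-1},|\xi|)|\xi|^{-7/4}d\xi\le Cr_N^{-1/4}$.

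For $r\ge\sqrt n$ we have $\eps=r/n\ge2\eta$, where $\eta=\frac12n^{-1/2}$. We apply the mean value property to $e^{-rw}\mathcal R(w)$ on discs of radius $\eta$. For $|\eps'-\eps|\le\eta$,
\[
e^{-r(\eps'-\eps)}\frac{\Lambda(\eps')}{\Lambda(\eps)}=e^{n(\eps'-\eps)^2/2}n^{-\vartheta(\eps'-\eps)}\le C\qquad\text{and}\qquad n\eps'\le2r.
\]
It follows that
\[
E(u)\le C\sqrt n\int_\eta^{\sqrt2+\eta}\int_{-L-1}^{L+1}\frac{|\mathcal R(\eps'+\ii\xi)|}{n\eps'\Lambda(\eps')}\,d\xi\,d\eps'.
\]
Again the right side does not depend on $u$. We have $|\eps'+\ii\xi|/(\sqrt n\,\eps')\le2(n^{-1/2}+|\xi|)$, so by \eqref{eq:R} its mean is at most
\[
C\int_0^\infty e^{-\delta\ell(\eps')^2/10}d\eps'\int_\R(n^{-1/2}+|\xi|)^{-7/4}d\xi\le C\ell^{-1/2}n^{3/8}\longrightarrow0.
\]
Hence $\E\sup_{u\in\mathcal L_N}E(u)\to0$.

\subsubsection{Asymptotics of $\mathcal M$}
Let $w=\eps+\ii\xi$ with $\eps=\eps_u$. Since $|W_\ell(\pm w)|\le Me^{\ell(\xi^2+\kappa^2)/2}$, for large $N$ we have
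\[
|\mathcal M(w)|\le2Mn^5\Lambda(\eps)e^{-n(\xi^2+\kappa^2)/4}.
\]
If $\kappa\ne0$, then $k\ne0$, and this proves \eqref{eq:goal}. If $\kappa=0$, it allows us to restrict the integral to $|\xi|\le n^{-1/2}\log n$. There $w\in K_\ell$ and
\[
\mathcal M(w)=w\,\mathsf a_n(w)\Big(V_\ell(w)-\frac{n^{2\vartheta w}-1}{w}\,W_\ell(-w)\Big).
\]
By \eqref{eq:super}, the second term in the bracket is at most
\[
C(\log n)\,n^{2\vartheta\eps}e^{-\ell\eps^2/2}W^\circ_\ell(0)\le C(\log n)\,W^\circ_\ell(0),
\]
which is $o(1)$ by Proposition~\ref{prop:trunc}(3). The first term is $\mathsf v(\eps)+o(1)$ by Proposition~\ref{prop:limit}. As $n^{-\ii\vartheta\xi}\to1$, we obtain
\[
\mathcal M(w)=n^{3/2}\Lambda(\eps)\,(\eps+\ii\xi)\,e^{\ii n\eps\xi-n\xi^2/2}\,(\mathsf v(\eps)+o(1)).
\]
If $r\ge\sqrt n$, then $n\eps=r$ and $\eps\ge n^{-1/2}$. The contribution of $\mathcal M$ to \eqref{eq:reflect} is then
\[
\frac{n^{3/2}\Lambda(\eps)}{2\pi}\int(\eps+\ii\xi)e^{-n\xi^2/2}\big(\hat\phi(0)\mathsf v(\eps)+o(1)\big)d\xi=\frac{r\Lambda(\eps)}{\sqrt{2\pi}}\big(\hat\phi(0)\mathsf v(\eps)+o(1)\big).
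\]
If $r_N\le r<\sqrt n$, then $\eps=0$, and by \eqref{eq:odd} the contribution is
\[
\frac{n^{3/2}}{2\pi}\int\xi\big(\hat\phi(0)\sin(r\xi)+O(|\xi|)\big)e^{-n\xi^2/2}(\mathsf v(0)+o(1))\,d\xi=\frac r{\sqrt{2\pi}}\big(e^{-r^2/2n}\hat\phi(0)\mathsf v(0)+o(1)\big).
\]
Here we used $|\sin(r\xi)|\le r|\xi|$, $r_N\to\infty$, and $\int_\R\xi\sin(r\xi)e^{-n\xi^2/2}d\xi=\sqrt{2\pi}\,rn^{-3/2}e^{-r^2/2n}$. This proves \eqref{eq:goal}. \qed

\subsection{Conclusion}\label{sec:concl}
We use a standard device from the theory of local limit theorems \cite[Chapter 10]{Breiman}. The function
\[
\phi_0(y)=y^{-4}\sin^4y+(y-1)^{-4}\sin^4(y-1)
\]
is admissible and comparable to $(1+|y|)^{-4}$. Every subsequence of $N$ has a further subsequence along which, almost surely, \eqref{eq:llt} holds for $F=\phi_0(y)$ and for all $F=\phi_0(y)^2e^{\ii(k'x+\tau y+k\psi)}$ with $k,k'\in\Z$ and $\tau$ rational. Fix such a subsequence and such an outcome. By compactness and the continuity of $\bar\mu_\gamma$, it suffices to show that $\nu_{N,u}(f)\to\bar\mu_\gamma(e^{-\gamma g}f)$ whenever $u=u_N\in[0,m_N-r_N]$ and $u/n\to\gamma$ along a further subsequence.

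Take any sequence $u\in\mathcal L_N$ with $u/n\to\gamma$. The measures $\frac nr\phi_0\,\rho_{N,u}$ have bounded mass, so the measures $\frac nr\phi_0^2\,\rho_{N,u}$ are bounded and tight. Their Fourier transforms converge on a dense set. They therefore converge weakly to $\Psi(\gamma)\phi_0(y)^2\bar\mu_\gamma(dx)\,dy\,d\psi$.

Let $F$ be bounded and continuous almost everywhere for this limit. Suppose that $F$ vanishes for $y\le-C$ and, if $\gamma=0$, also for $y\ge C$. Then $Fe^{-\gamma_uy}/\phi_0^2$ converges uniformly to a bounded function, and hence
\begin{equation}\label{eq:weak}
\frac1{\mathsf g(u)}\cdot\frac nr\int F(x,S_n-u,\psi_N)\,dx\longrightarrow\Psi(\gamma)\int Fe^{-\gamma y}\,\bar\mu_\gamma(dx)\,dy\,d\psi.
\end{equation}
By \eqref{eq:lltmean}, the same holds for expectations, with the factor $n/r$ removed and $dx$ in place of $\bar\mu_\gamma(dx)$.

Suppose $\gamma>0$ and take $F=f(x)\1\{y+h(\psi)\ge g(x)\}$. With $c_\gamma=\gamma^{-1}\Psi(\gamma)\int e^{\gamma h}d\psi>0$, we get
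\[
\frac n{r\,\mathsf g(u)}\int f\,\1\{X_N\ge u+g\}\,dx\to c_\gamma\,\bar\mu_\gamma(e^{-\gamma g}f),\qquad\frac{\P(X_N(0)\ge u)}{\mathsf g(u)}\to c_\gamma.
\]
For the second limit we used that the law of $X_N(x)$ does not depend on $x$. The ratio of these two limits is the claim.

Suppose $\gamma=0$ and $u\ge0$. We may assume $f\ge0$. Let $\chi:\T\to[0,1]$ be continuous. Since \eqref{eq:weak} holds along arbitrary sequences of levels, we have, uniformly for $-\log n\le s\le n$,
\[
\int f\,\chi(\psi_N)\,\1\{s\le S_n<s+1\}\,dx=\mathsf g(s)\big(Q(s_+/n)+o(1)\big).
\]
Here $Q$ is continuous on $[0,1]$, and $Q(0)=\int f\int\chi$ because $\sqrt2\,\bar\mu_0=dx$. Also $|\{S_n\ge n\}|=O(\mathsf g(n))$ by \eqref{eq:weak}.

Fix $b\in\R$ and sum over $s=u+b,u+b+1,\dots$ Since $u=o(n)$, the sum of the $\mathsf g(s)$ is asymptotic to $G(u)=\int_u^\infty\mathsf g$. For each $\eta>0$, the terms with $s\ge\eta n$ are negligible. Thus
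\[
\int f\,\chi(\psi_N)\,\1\{S_n\ge u+b\}\,dx=\Big(\int f\int\chi+o(1)\Big)G(u).
\]
If $\chi$ vanishes near $0$ and $b$ is large enough, then
\[
\chi(\psi_N)\1\{S_n\ge u+b\}\le\1\{X_N\ge u+g\}\le\1\{S_n\ge u-b\}.
\]
Letting $\int\chi\uparrow1$ gives $G(u)^{-1}\int f\1\{X_N\ge u+g\}dx\to\int f$. The same argument for expectations gives $\P(X_N(0)\ge u)\sim G(u)$. As $n/r\to1/\sqrt2$, we conclude that $\nu_{N,u}(f)\to\bar\mu_0(f)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Verification of assumptions for the C$\beta$E}\label{sec:cbe}

\subsection{The coupling and GMC convergence}
Let $\alpha_0,\alpha_1,\dots$ be independent and rotation invariant in the unit disc, with $\P(|\alpha_k|^2\ge y)=(1-y)^{\beta(k+1)/2}$. Let $\omega$ be independent of them and uniform on $\T$. Define $\Phi_0=\Phi_0^*=1$ and
\[
\Phi_{k+1}(z)=z\Phi_k(z)-\bar\alpha_k\Phi_k^*(z),\qquad\Phi^*_{k+1}(z)=\Phi_k^*(z)-\alpha_kz\Phi_k(z).
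\]
By \cite{KN}, $P_N(z)=\Phi^*_{N-1}(z)-e^{\ii\omega}z\Phi_{N-1}(z)$ is a C$\beta$E characteristic polynomial. We recall some standard facts; see \cite[Section 1.2]{LN}. The polynomial $\Phi_k^*$ has no zero in the closed unit disc, and $z\Phi_k/\Phi_k^*$ is a Blaschke product. Let $B_k(x)$ and $L_k(x)$ be the values at $e^{\ii x}$ of this product and of $\log\Phi_k^*$, where $\log\Phi_k^*(0)=0$. Write $e_{p,q}(\alpha)=(1-\alpha)^p(1-\bar\alpha)^q$. Then
\begin{equation}\label{eq:rec}
L_{k+1}=L_k+\log(1-\alpha_kB_k),\qquad B_k=e^{\ii(k+1)x-2\ii\Im L_k},\qquad B_{k+1}=e^{\ii x}B_k\,e_{-1,1}(\alpha_kB_k).
\end{equation}

With $k(t)=\lfloor e^t\rfloor-1$, set
\[
S_t+\ii T_t=\sigma\sqrt\beta\,L_{k(t)},
\]
and let $\F_t$ be generated by $\omega$ and $(\alpha_k)_{k<k(t)}$. Since $\log P_N(e^{\ii x})=L_{N-1}+\log(1-e^{\ii\omega}B_{N-1})$, the field \eqref{eq:XN} has the form \eqref{eq:general}, with
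\[
h(\psi)=\sqrt\beta\,\Re\big(\sigma\log(1-e^{\ii\psi})\big),\qquad\psi_N=\omega+Nx-2\Im L_{N-1}.
\]
To identify the limit we use the following result.

\begin{theorem}[{Lambert and Najnudel \cite[Theorem 2]{LN}}]\label{thm:LN}
Let $X$ be the Gaussian boundary field of $\lim_k\sqrt\beta\,\Re(\sigma\log\Phi_k^*)$. For $0\le\gamma<\sqrt2$, the measures $e^{\gamma S_t(x)}dx/\E e^{\gamma S_t(0)}$ converge weakly, almost surely, to the GMC measure $\mu_\gamma$ of $X$.
\end{theorem}

\subsection{Verification of Assumptions~\ref{ass:one} and~\ref{ass:two}}

\begin{lemma}\label{lem:step}
Let $p,q,p',q'$ lie in a bounded subset of $\C$, with $\Re(p+q)\ge-1/8$ and $\Re(p'+q')\ge-1/8$. Uniformly for $|B|=|B'|=1$,
\[
\E\big[e_{p,q}(\alpha_kB)\,e_{p',q'}(\alpha_kB')\big]=1+\frac{2(pB+p'B')(q\bar B+q'\bar B')}{\beta(k+1)}+O\big((k+1)^{-3/2}\big).
\]
\end{lemma}

\begin{proof}
We have $|e_{p,q}(\alpha)|\le C|1-\alpha|^{-1/8}$, so by rotation invariance the product is bounded in $L^2$. The event $|\alpha_k|>1/2$ therefore contributes an amount exponentially small in $k$. On its complement we expand to second order. Rotation invariance removes all terms except the constant and the multiple of $|\alpha_k|^2$. Finally, $\E|\alpha_k|^2=(1+\beta(k+1)/2)^{-1}$ and $\E|\alpha_k|^3=O((k+1)^{-3/2})$.
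\end{proof}

Let $a=1/(8\sqrt\beta)$. For $\Re z\ge-a$ and $\kappa\in\R$, put
\[
p=\tfrac12\sqrt\beta\,\sigma(z+\kappa),\qquad q=\tfrac12\sqrt\beta\,\bar\sigma(z-\kappa).
\]
Then $\Re(p+q)\ge-1/8$ and $4pq=\beta(z^2-\kappa^2)$. With $K=k(s)$ and $K'=k(t)$,
\[
\mathcal E_{s,t}^{z,\kappa}(x)=e^{-(z^2-\kappa^2)(t-s)/2}\prod_{K\le k<K'}e_{p,q}(\alpha_kB_k(x)).
\]
For fixed $x$, the variable $\alpha_kB_k(x)$ has the law of $\alpha_k$ and is independent of $\omega,\alpha_0,\dots,\alpha_{k-1}$. Also $\sum_{K\le k<K'}(k+1)^{-1}=t-s+O(e^{-s})$. So Lemma~\ref{lem:step} with $p'=q'=0$ gives Assumption~\ref{ass:one} for any $c\le1/2$.

For Assumption~\ref{ass:two} we exploit the rotation of the relative phase $D_k=B_k(x)\overline{B_k(y)}$, as in \cite{Killip,CMN}. Write $\E_s=\E[\,\cdot\,|\F_s]$. For $K\le k\le K'$, let
\[
G_k=\prod_{K\le j<k}e_{p,q}(\alpha_jB_j(x))\,e_{\bar q,\bar p}(\alpha_jB_j(y)),\qquad y_k^\pm=\E_s[G_kD_k^{\pm1}].
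\]
With $\lambda=\Re(z^2-\kappa^2)$, the quantity to be estimated is $e^{-\lambda(t-s)}\E_sG_{K'}$. The modulus $|G_k|$ is the same product with $(z,\kappa)$ replaced by $(\Re z,0)$, so $\E_s|G_k|\le C$ by Lemma~\ref{lem:step}.

By \eqref{eq:rec}, the factors $D_k^{\pm1}$ shift the pairs of exponents by $\pm(-1,1)$, which preserves the hypotheses of the lemma. Hence $y^\pm_{k+1}=e^{\pm\ii(x-y)}y_k^\pm+O(e^{-s})$. There are $O(e^s)$ indices, so summing this identity gives
\begin{equation}\label{eq:osc}
\Big|\sum_{K\le j<k}y_j^\pm\Big|\le\frac C{|x-y|},\qquad K\le k\le K'.
\end{equation}
Let $\pi_k=((k+1)/(K+1))^\lambda$. Another application of the lemma gives
\[
\frac{\E_sG_{k+1}}{\pi_{k+1}}-\frac{\E_sG_k}{\pi_k}=\frac{2(|p|^2y_k^++|q|^2y_k^-)}{\beta(k+1)\pi_k}+O(e^{-3s/2}).
\]
The weights $1/((k+1)\pi_k)$ are monotone and $O(e^{-s})$. Summing by parts and using \eqref{eq:osc}, we obtain
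\[
e^{-\lambda(t-s)}\E_sG_{K'}=1+O(e^{-s/2})+O\big((e^s|x-y|)^{-1}\big).
\]
The left side is also bounded, so Assumption~\ref{ass:two} holds for any $c\le1/2$.

\subsection{Verification of Assumption~\ref{ass:peak}}
Let $k=k(j)$, so that $k+1\le e^j$. For $\sigma=1$, Bernstein's inequality gives $|\partial_x\Phi_k^*(e^{\ii x})|\le k\max|\Phi_k^*|$. Thus $|\Phi_k^*|\ge e^{-1/\sqrt\beta}\max|\Phi_k^*|$ on an arc of measure at least $ce^{-j}$, if $c$ is small.

For $\sigma=\pm\ii$, the argument of a Blaschke product increases along the circle, so $\partial_x\Im L_k\le(k+1)/2$ by \eqref{eq:rec}. Hence $S_j\ge\max S_j-1$ on an arc of measure at least $ce^{-j}$ on one side of a maximizer.

\subsection{Conclusion}
Theorem~\ref{thm:cbe} now follows from Theorems~\ref{thm:main} and~\ref{thm:LN}.

\begin{proof}[Proof of Corollary~\ref{cor:FK}]
Since $\Gamma(1+y)=y\Gamma(y)$,
\[
\Gamma\Big(1-\frac{u_N^2}{m_N^2}\Big)\frac{m_N-u_N}{\log N}\longrightarrow c'_\gamma:=\frac{2\,\Gamma(2-\gamma^2/2)}{\sqrt2+\gamma}.
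\]
By Theorem~\ref{thm:cbe}, the variable in the corollary converges in probability to $c'_\gamma\bar\mu_\gamma(\T)$. For $\gamma<\sqrt2$ this equals $\Gamma(1-\gamma^2/2)\mu_\gamma(\T)$, whose law is given by \eqref{eq:FB}. The case $\gamma=\sqrt2$ follows by continuity in $\gamma$. Finally, with $r=m_N-u_N$,
\[
\frac{\Gamma\big(1-u_N^2/(2\log^2N)\big)}{\Gamma(1-u_N^2/m_N^2)}\sim\frac r{r+\vartheta\log\log N},
\]
which tends to one if and only if $r/\log\log N\to\infty$.
\end{proof}

\appendix
\section{A ballot estimate}\label{sec:ballot}

The estimates of this appendix are of a standard type. We prove them because we need uniformity for increments that are not identically distributed. The first proof follows an idea of \cite{DSW}.

\begin{lemma}\label{lem:surv}
Let $R_s=\xi_1+\dots+\xi_s$, $s\le L$, where the $\xi_i$ are independent and centered. Suppose that $\E e^{|\xi_i|}\le C_0$ and $\E R_s^2\ge s-C_0$. There is a constant $C$, depending only on $C_0$, such that for $k\ge0$,
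\[
\P\big(R_s\ge-k-C_0s^{1/4}\text{ for all }s\le L\big)\le C(1+k)L^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first time at which the inequality fails, with $\tau=\infty$ if there is none. Let $Q=\E(\tau\wedge L)^{1/4}$. Both $(R_s)_+$ and $\1\{\tau>s\}$ are increasing in the $\xi_i$. By the Harris inequality and optional stopping,
\[
\E(R_s)_+\,\P(\tau>s)\le\E(R_{\tau\wedge s})_+=\E(R_{\tau\wedge s})_-\le k+C_0Q+\E|\xi_{\tau\wedge s}|.
\]
Moreover $\E|\xi_{\tau\wedge s}|\le Q+\sum_i\E(|\xi_i|-i^{1/4})_+\le Q+C$. Since $\E R_s^4\le Cs^2$, H\"older's inequality gives $\E(R_s)_+\ge\sqrt s/C$ for $s\ge2C_0$. Thus $\P(\tau>s)\le C(1+k+Q)s^{-1/2}$ for $1\le s\le L$. For any integer $s_0\ge1$, it follows that
\[
Q\le s_0^{1/4}+\sum_{s_0\le s<L}s^{-3/4}\P(\tau>s)\le s_0^{1/4}+Cs_0^{-1/4}(1+k+Q).
\]
Choosing $s_0$ large gives $Q\le C(1+k)$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:ballot}
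Under Assumption~\ref{ass:one}, the bound \eqref{eq:ballot} holds. Moreover $\E[e^{\sqrt2S_j(x)-j};\B_j(x)]\le C_*Aj^{-1/2}$ for $j\ge1$.
\end{lemma}

\begin{proof}
Let $\widetilde\P$ have density proportional to $e^{\sqrt2S_j(x)}$, and let $Y_i=\sqrt2i-S_i(x)$. Under $\widetilde\P$, the increments of $(Y_i)_{i\le j}$ are independent. The $i$th one has Laplace transform $e^{\zeta^2/2}+O(e^{-ci})$ for complex $|\zeta|\le1$. So they have uniformly bounded exponential moments, means $O(e^{-ci})$ and variances $1+O(e^{-ci})$. Centering changes their partial sums by $O(1)$. Lemma~\ref{lem:surv} therefore applies to them, in either order and with either sign.

On $\B_j(x)$ we have $Y_i\ge d_i-A\ge-A$ for $i\le j$. The second claim now follows from Lemma~\ref{lem:surv} and \eqref{eq:Psi}.

Let $E$ be the event in \eqref{eq:ballot} and $L=\lfloor j/3\rfloor$. By \eqref{eq:dq}, $E$ implies that
\[
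Y_i\ge-A\ \ (i\le L),\qquad Y_{j-s}-Y_j\ge-k-1-\vartheta\log(1+s)\ \ (s\le L),\qquad Y_j-d_j+A\in[k,k+1).
\]
The first two conditions concern the first $L$ and the last $L$ increments. Given these increments, the third condition confines $Y_{j-L}-Y_L$ to a unit interval. This has probability $O((1+j)^{-1/2})$ by the Berry--Esseen theorem. Hence $\widetilde\P(E)\le C_*A(1+k)(1+j)^{-3/2}$. Undoing the change of measure,
\[
\P(E)\le C_*e^{j}e^{-\sqrt2(b_j+A-k)}\,\widetilde\P(E)\le C_*A(1+k)e^{\sqrt2(k-A)}e^{-j}q_j.\qedhere
\]
\end{proof}

\end{document}
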